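# Generically semisimple quantum cohomology converges

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a formal Frobenius manifold with Euler field converges as soon as it is semisimple at the generic point. The algebra at the origin is arbitrary, and the origin may be a large radius limit. Hence a smooth projective variety with generically semisimple big quantum cohomology has convergent Gromov–Witten potentials in every genus. This settles the semisimple case of the convergence problem in Dubrovin's 1998 ICM address. We also prove isomonodromy and a monodromy theorem along every stratum of the caustic, however many idempotents are lost.

## 1. Introduction

### The problem and previous results

The *caustic* of a generically semisimple Frobenius manifold is the locus where the multiplication is not semisimple. Quantum cohomology is defined by formal power series centred at a point of this kind, the large radius limit, where only the unit survives as a nonzero idempotent. The analytic theory cannot be applied until these series are known to converge.

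Convergence is expected for all smooth projective varieties [KM]. It is Problem 1 in Dubrovin's ICM address [D2, §4.2], where he writes: "Hopefully, in the semisimple case the convergence can be proved on the basis of the differential equations". The following was known.

- Cotti [C1] proved convergence when the algebra is semisimple *at the origin*; see [C2] for flat F-manifolds. This covers Fano manifolds whose *small* quantum cohomology is generically semisimple.
- Convergence holds for toric varieties and Fano manifolds with divisor-generated cohomology (Iritani [I1]), and for odd-dimensional projective complete intersections (Zinger [Z]). It was recently proved for all $G/P$ (Li–Liu–Yu–Zhang [LLYZ]) and for GKM manifolds (Milanov [Mi], Iritani [I3]).
- For general varieties, McLean [Mc] proved a bound that is factorial in the degree. It does not give convergence.
- Coates and Iritani [CI] deduced convergence in all genera from generic semisimplicity *together with* genus-zero convergence.

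For analytic Frobenius manifolds, isomonodromy was extended to semisimple points with coalescing eigenvalues by Cotti–Dubrovin–Guzzetti [CDG]. Reyes [R] treated caustic points where one idempotent is lost, under a non-degeneracy condition; see also [G]. He computed the formal exponents there and asked what happens when more idempotents are lost.

### Results

Let $R=\mathbb C[[x_1,\dots,x_n]]$, with maximal ideal $\mathfrak m$, and fix $0\le r\le n$. Put $D_i=x_i\partial/\partial x_i$ for $i\le r$ and $D_i=\partial/\partial x_i$ for $i>r$. Let $V$ be a vector space with basis $e_1,\dots,e_n$ and a distinguished vector $e$.

A **homogeneous system** consists of $\mu\in\operatorname{End}V$ and $U,C_1,\dots,C_n\in\operatorname{End}V\otimes R$ satisfying

$$
C_ie=e_i,\qquad [C_i,C_j]=0,\qquad [U,C_i]=0,\qquad D_iU=C_i-[\mu,C_i]. \tag{1.1}
$$

It is **generically semisimple** if the $C_i$ are diagonalizable over an algebraic closure of $\operatorname{Frac}R$.

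A formal Frobenius manifold with flat unit $e$, Euler field $E$ and charge $d$ gives such a system with $r=0$. In flat coordinates, take
$$C_i=e_i\circ,\qquad U=E\circ,\qquad \mu=\tfrac{2-d}{2}-\nabla E.$$
The last equation in (1.1) is $\mathcal L_E(\circ)=\circ$. No metric enters (1.1), so flat F-manifolds with affine Euler field are included. Quantum cohomology gives such a system with $r=b_2$, where $x_1,\dots,x_r$ are the exponentiated divisor coordinates.

**Theorem A.** *Let $(\mu,U,C_i)$ be a generically semisimple homogeneous system.*

1. *The series $U,C_1,\dots,C_n$ converge in a neighbourhood of the origin.*
2. *There is an integer $L$ such that any homogeneous system $(\mu,U',C_i')$ with $U'\equiv U \bmod \mathfrak m^L$ equals $(\mu,U,C_i)$.*

Both the Euler field and generic semisimplicity are needed. Let $f$ be a divergent series. The potential $\frac12t_1^2t_2+f(t_2)$ solves WDVV and is generically semisimple. The potential $\frac12t_1^2t_4+t_1t_2t_3+f(t_2)$ solves WDVV and has the Euler field $t_1\partial_1-t_3\partial_3-2t_4\partial_4$.

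Now let $M$ be a connected, generically semisimple, analytic Frobenius manifold. Its deformed connection gives, at each $p\in M$, the equation

$$
\frac{dY}{dz}=\Big(\frac{\mu}{z}-U(p)\Big)Y. \tag{1.2}
$$

**Theorem B.** *Let $p$ be any point of $M$.*

1. *Equation (1.2) has unramified exponential type. That is, over $\mathbb C((1/z))$ it is isomorphic to $\bigoplus_u e^{-uz}\otimes\mathcal R_u$, where $u$ runs over the eigenvalues of $U(p)$ and $\mathcal R_u$ is regular singular. The monodromy eigenvalues of each $\mathcal R_u$ are roots of unity.*
2. *The family (1.2) is strongly isomonodromic along every locally closed submanifold on which $U$ has a constant number of distinct eigenvalues. That is, the formal monodromy, Stokes matrices and central connection matrix can locally be chosen constant.*
3. *Let $S$ be the Stokes matrix at a nearby point where $U$ has simple spectrum, for a direction admissible at both points. Let $S_u$ be its diagonal block indexed by the eigenvalues near $u$. Then the monodromy of $\mathcal R_u$ is conjugate to $S_u^TS_u^{-1}$.*
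4. *Suppose $U(p)$ is diagonalizable. Let $(M,p)=\prod M_\alpha$ be the decomposition into irreducible F-manifolds, with units $\varepsilon_\alpha$, and write $E(p)=\sum u_\alpha\varepsilon_\alpha(p)$. Let $w_{\alpha,j}$ be the eigenvalues on $T_pM_\alpha$ of the linear part of $E-\sum u_\beta\varepsilon_\beta$, and let $\bar w_\alpha$ be their mean. Then the exponents of formal monodromy are the numbers $\bar w_\alpha-w_{\alpha,j}$.*

For a factor $I_2(m)$ the weights are $1$ and $2/m$. Part 4 then gives Reyes's exponents $\pm\frac{m-2}{2m}$.

**Corollary C.** *Let $X$ be a smooth projective variety whose even big quantum cohomology is semisimple over the fraction field of its formal coefficient ring.*

1. *The genus-zero Gromov–Witten potential converges near the large radius limit.*
2. *The descendant potentials of all genera converge, in the sense of NF-convergence of [CI].*
3. *Finitely many genus-zero invariants determine the genus-zero potential, through WDVV and the unit, divisor and dimension axioms.*
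4. *At every point of the resulting analytic Frobenius manifold, the quantum connection has unramified exponential type and quasi-unipotent formal monodromy.*

No positivity, torus action or mirror is assumed. Generic semisimplicity passes to projective bundles [IK], to blow-ups at points [B], and to blow-ups along smooth centres that themselves have the property [I2]. So the corollary applies, for example, to all rational surfaces and all $\overline M_{0,n}$.

Part 1 shows that the convergence hypothesis in Dubrovin's conjecture and Gamma conjecture II (see [HKLS]) follows from formal semisimplicity. Part 4 proves, for these varieties, the exponential type property conjectured in [KKP]. That property was known for the small quantum connection of monotone manifolds [PS, Ch].

Convergence without semisimplicity remains open, and our integer $L$ is not effective.

### Method

On a general line through the origin, $U$ satisfies a rational ordinary differential equation. Its denominator may vanish to high order, so the equation could have divergent formal solutions. We show that its linearization along $U$ is nevertheless regular singular.

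Modulo explicit solutions, the linearization is the fibre at $\lambda=0$ of a second structure connection [D1, MM], with $U$ replaced by $\operatorname{ad}U$. We prove that such fibres are regular singular by a maximum principle on the tree of discs in $\mathbb C((s))$. This is a formal counterpart of Deligne's regularity criterion [De]. The use of convexity properties of irregularity is inspired by André [A] and Kedlaya [Ke].

## 2. Regularity for formal isomonodromic deformations

Put $K=\mathbb C((s))$, $\mathcal O=\mathbb C[[s]]$ and $\theta=s\,d/ds$. Let $v$ be the $s$-adic valuation. The valuation of a matrix is the minimum over its entries.

A system $\theta X=JX$ over $K$ is *regular singular* if $T^{-1}(JT-\theta T)$ has no pole for some invertible $T$ over $K$. This property can be tested after adjoining a root of $s$. It is stable under subquotients and extensions [Ka, §11].

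**Proposition 2.1.** *Let $B\in M_N(\mathbb C)$ and $U,C\in M_N(K)$. Suppose that $U$ is diagonalizable over $K$, with spectral decomposition $U=\sum_u uP_u$, and that*
$$C=\sum_u(\theta u)P_u,\qquad \theta U=C+[B,C].$$
*Then the following system is regular singular:*
$$\theta X=B\Gamma X,\qquad \Gamma=\sum_{u\ne0}\frac{\theta u}{u}P_u. \tag{2.1}$$

The difficulty is that the projectors $P_u$ may have poles.

**Proof.** Let $F=K(\lambda)$, and extend $\theta$ by $\theta\lambda=0$. Put $Q=(\lambda-U)^{-1}$ and consider

$$
\partial_\lambda X=BQX,\qquad \theta X=-BCQX. \tag{2.2}
$$

This system is integrable. Indeed, $\theta Q=Q(\theta U)Q$, $\partial_\lambda Q=-Q^2$ and $CQ=QC$, so
$$\theta(BQ)+\partial_\lambda(BCQ)=BQ[B,C]Q=[BQ,BCQ].$$

For a derivation $\delta\in F\theta+F\partial_\lambda$, define matrices $G_{\delta,k}$ by $\delta^kX=G_{\delta,k}X$. Explicitly,

$$
G_{\delta,1}=\sum_u BP_u\frac{\delta(\lambda-u)}{\lambda-u},\qquad G_{\delta,k+1}=\delta G_{\delta,k}+G_{\delta,k}G_{\delta,1}. \tag{2.3}
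$$

*Step 1: discs and growth rates.* A disc is a set $\xi=D(a,\ell)=a+s^\ell\mathcal O$, with $a\in K$ and $\ell\in\mathbb Z$. Its coordinate $t=(\lambda-a)/s^\ell$ embeds $F=K(t)$ in $\mathbb C(t)((s))$. This gives a valuation $v_\xi$ on $F$, with
$$v_\xi\Big(\sum c_jt^j\Big)=\min_j v(c_j)\qquad(c_j\in K).$$
The derivation $s\partial_s$ at fixed $t$ is
$$\theta_\xi=\theta+\big(\theta a+\ell(\lambda-a)\big)\partial_\lambda.$$

Let $\mathcal D_\xi$ be the set of $\delta\in F\theta+F\partial_\lambda$ with $v_\xi(\delta s/s)\ge0$ and $v_\xi(\delta t)\ge0$. Since $\delta=(\delta s/s)\theta_\xi+(\delta t)\partial_t$, such a derivation does not decrease $v_\xi$. Changing the centre $a$ translates $t$ by an element of $\mathcal O$. Hence $v_\xi$ and $\mathcal D_\xi$ depend only on the disc.

For $\delta\in\mathcal D_\xi$, put
$$\gamma_\xi(\delta)=\limsup_{k\to\infty}\frac1k\max\big(0,-v_\xi(G_{\delta,k})\big),\qquad \rho(\xi)=\sup_{\delta\in\mathcal D_\xi}\gamma_\xi(\delta).$$
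The number $\gamma_\xi(\delta)$ is unchanged by a gauge transformation $X=TX'$ over a finite extension of $\mathbb C(t)((s))$. Indeed, Leibniz's rule gives
$$v_\xi(G_{\delta,k})\ge\min_{j\le k}v_\xi(G'_{\delta,j})+v_\xi(T)+v_\xi(T^{-1}),$$
and symmetrically. Also, by the recursion in (2.3), in any gauge

$$
\gamma_\xi(\delta)\le\max\big(0,-v_\xi(G_{\delta,1})\big). \tag{2.4}
$$

*Step 2: $\rho(\xi)=\gamma_\xi(\theta_\xi)$.* Apply the Turrittin–Levelt theorem [L] with ground field $\mathbb C(t)$. It gives a finite extension $k'$ of $\mathbb C(t)$ and a gauge over some $k'((s^{1/h}))$ in which $\theta_\xi$ has matrix
$$\Theta=\bigoplus_j(\varphi_jI+\Lambda_j).$$
Here the $\varphi_j\in s^{-1/h}k'[s^{-1/h}]$ are distinct. Each $\Lambda_j$ is a matrix over $k'$, no two of whose eigenvalues differ by a nonzero element of $\frac1h\mathbb Z$.

Let $\rho_0\ge0$ be the largest pole order of the $\varphi_j$. If $\varphi_j\neq0$, the $j$-th block of the $k$-th iterate has the same leading term as $\varphi_j^kI$. Therefore $\gamma_\xi(\theta_\xi)=\rho_0$.

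Extend $\partial_t$ to $k'$, and let $H$ be its matrix in this gauge. Integrability reads
$$\theta_\xi H=\partial_t\Theta+[\Theta,H].$$
An off-diagonal block satisfies
$$\theta_\xi H_{ij}=(\varphi_i-\varphi_j)H_{ij}+\Lambda_iH_{ij}-H_{ij}\Lambda_j.$$
Since $\varphi_i-\varphi_j$ has a pole, $H_{ij}=0$. For $q<-\rho_0$, the coefficient $H_q$ of $s^q$ in $H_{jj}$ satisfies $qH_q=[\Lambda_j,H_q]$, so it vanishes.

Thus $\Theta$ and $H$ both have valuation at least $-\rho_0$. By (2.4), $\gamma_\xi(\delta)\le\rho_0$ for every $\delta\in\mathcal D_\xi$, as required.

The computation of $\gamma_\xi(\theta_\xi)$ also applies with ground field $\mathbb C$. It shows that *a system over $K$ is regular singular if and only if the growth rate of its iterates is zero*.

*Step 3: $\rho$ is subharmonic.* Let $\Sigma\subset K$ consist of $0$ and the eigenvalues of $U$. The neighbours of $D(a,\ell)$ are its parent $D(a,\ell-1)$ and its children $D(a+cs^\ell,\ell+1)$, for $c\in\mathbb C$.

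The discs meeting $\Sigma$ form a connected, locally finite tree $\mathcal T$. Let $\mathcal N(\xi)$ be the set of neighbours of $\xi$ in $\mathcal T$. We claim that

$$
\rho(\xi)\le\frac1{|\mathcal N(\xi)|}\sum_{\zeta\in\mathcal N(\xi)}\rho(\zeta)\qquad(\xi\in\mathcal T). \tag{2.5}
$$

For $g\in F^\times$, put $\sigma(g)=\sum_{\zeta\in\mathcal N(\xi)}(v_\zeta(g)-v_\xi(g))$. Then $\sigma(g_1g_2)=\sigma(g_1)+\sigma(g_2)$.

First let $u\in\Sigma$. We have $v_{D(a,\ell)}(\lambda-u)=\min(\ell,v(a-u))$. If $u\notin\xi$, every term of $\sigma(\lambda-u)$ is zero. If $u\in\xi$, the parent contributes $-1$, the child containing $u$ contributes $1$, and the other children contribute $0$. So $\sigma(\lambda-u)=0$.

Next let $g\in K[t]$ be nonzero. Scale it so that $v_\xi(g)=0$, and let $\bar g\in\mathbb C[t]$ be its reduction. The parent has coordinate $st$, and the child indexed by $c$ has coordinate $(t-c)/s$. Expanding in these coordinates gives $v_\zeta(g)\le-\deg\bar g$ for the parent and $v_\zeta(g)\le\operatorname{ord}_c\bar g$ for that child. Hence $\sigma(g)\le0$.

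So $\sigma(g)\le0$ whenever the finite poles of $g$ lie in $\Sigma$. Equivalently, $-v_\xi(g)$ is at most the average of the $-v_\zeta(g)$.

This applies to every entry of $G_{\theta_\xi,k}$. Moreover, $\theta_\xi$ multiplies the coordinates $st$ and $(t-c)/s$ by $1$ and $-1$ respectively. Hence $\theta_\xi\in\mathcal D_\zeta$ for every neighbour $\zeta$. It follows that $\gamma_\xi(\theta_\xi)$ is at most the average of the numbers $\gamma_\zeta(\theta_\xi)\le\rho(\zeta)$. By Step 2, this is (2.5).

*Step 4: $\rho$ vanishes on $\mathcal T$.* For $\delta\in\mathcal D_\xi$ we have $v_\xi(\delta(\lambda-u)/(\lambda-u))\ge0$. By (2.3) and (2.4), $\rho$ is therefore bounded by the largest pole order of the matrices $BP_u$.

For $\xi=D(0,\ell)$ with $\ell\ll0$,
$$G_{\theta_\xi,1}=\ell B+\sum_uBP_u\frac{\ell u-\theta u}{\lambda-u}.$$
The fraction has valuation at least $v(u)-\ell$. Hence $\rho(D(0,\ell))=0$ for $\ell\ll0$.

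Apart from this ray and finitely many vertices, $\mathcal T$ consists of the rays $D(u,\ell)$ with $u\in\Sigma$ and $\ell\gg0$. On each of them, (2.5) says that $\rho$ is convex in $\ell$. Being bounded, it is nonincreasing there.

Thus $\rho$ attains its maximum on $\mathcal T$. By (2.5) and connectedness it is constant, and hence zero.

*Step 5: restriction to $\lambda=0$.* Choose $\xi=D(0,\ell)$ containing no nonzero element of $\Sigma$. Since $\theta t=-\ell t$, we have $\theta\in\mathcal D_\xi$. So $\gamma_\xi(\theta)=0$.

The term $u=0$ does not contribute to $G_{\theta,1}$. Every entry of $G_{\theta,k}$ therefore has the form
$$g=P(\lambda)\Big/\prod_{u\ne0}(\lambda-u)^{m_u},\qquad P\in K[\lambda].$$
Since $v_\xi(\lambda-u)=v(u)$ and $v_\xi(P)\le v(P(0))$, we get $v(g(0))\ge v_\xi(g)$.

Evaluation at $\lambda=0$ commutes with $\theta$, and $G_{\theta,1}(0)=B\Gamma$. So the matrices $G_{\theta,k}(0)$ are the iterates of (2.1), and their growth rate is zero. By Step 2, (2.1) is regular singular. ∎

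## 3. Two convergence lemmas

Both lemmas are essentially classical. The first is a version for systems of the regular case of Malgrange's theorem [M1].

**Lemma 3.1.** *Let $f=P/q$, where $P\in\mathbb C[s,y]^N$, $q\in\mathbb C[s,y]$ and $y=(y_1,\dots,y_N)$. Let $\hat y\in\mathcal O^N$ satisfy $q(s,\hat y)\ne0$ and $\theta\hat y=f(s,\hat y)$. Suppose that $\theta X=JX$ is regular singular, where $J=\partial_yf(s,\hat y)$.*

*Then $\hat y$ converges. For large $L$, it is the only formal solution in its class modulo $s^L$.*

**Proof.** Choose $T$ such that $\Lambda=T^{-1}(JT-\theta T)$ has no pole. This condition is $s$-adically open and survives multiplication of $T$ by a power of $s$. So we may assume $T$ is polynomial in $s$.

Put $\nu=v(q(s,\hat y))$ and $b=-v(T^{-1})\ge0$. Choose $m>3\nu+b$ such that $\Lambda(0)-m$ has no positive integer eigenvalue. Let $y_0$ be the truncation of $\hat y$ modulo $s^L$, where $L>m+b$.

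The substitution $y=y_0+s^mTw$ gives $\theta w=g(s,w)$, with
$$g=s^{-m}T^{-1}\big(f(s,y_0+s^mTw)-\theta y_0\big)-T^{-1}(\theta T)w-mw.$$
The polynomial $s^{-\nu}q(s,y_0+s^mTw)$ is nonzero at the origin. So $g$ is meromorphic near the origin, with at most a pole along $s=0$.

Expand $g$ in powers of $w$. The derivatives of order $j$ of $f$ at $y_0$ have valuation at least $-(j+1)\nu$. Hence the coefficients of degree $j\ge2$ in $g$ have valuation at least
$$(j-1)m-(j+1)\nu-b\ge0.$$
As $L\to\infty$, the constant coefficient tends $s$-adically to $0$, and the linear coefficient tends to $\Lambda-m$. So for large $L$ the function $g$ is holomorphic, and
$$g=(\Lambda(0)-m)w+h(s,w),\qquad h=O(|s|+|w|^2).$$

A solution $y\equiv\hat y\bmod s^L$ corresponds to a series $w=\sum_{k\ge1}w_ks^k$ satisfying
$$(k+m-\Lambda(0))w_k=[s^k]\,h(s,w).$$
The right side involves only $w_1,\dots,w_{k-1}$. This proves uniqueness.

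Let $c$ bound the norms of $(k+m-\Lambda(0))^{-1}$ for $k\geq1$. Write $h=\sum h_{j\alpha}s^jw^\alpha$ and put $H(s,W)=\sum\|h_{j\alpha}\|s^jW^{|\alpha|}$, using the sup norm. By induction, $w$ is majorized by the solution of $W=cH(s,W)$ with $W(0)=0$. That solution converges by the implicit function theorem. ∎

**Lemma 3.2.** *Let $f\in R$. If $f(sa)\in\mathbb C[[s]]$ converges for every $a$ in a nonempty open subset of $\mathbb C^n$, then $f$ converges.*

**Proof.** Write $f=\sum f_k$ with $f_k$ homogeneous of degree $k$. By Baire's theorem, there are $A>0$ and a closed ball, of centre $a_0$ and radius $\epsilon$, on which $|f_k|\le A^{k+1}$ for all $k$.

For $|b|\le\epsilon$, the number $f_k(b)$ is the coefficient of $\tau^k$ in $f_k(a_0+\tau b)$. Cauchy's estimate gives $|f_k(b)|\le A^{k+1}$. So $\sum f_k$ converges uniformly near $0$. ∎

## 4. Proof of Theorem A

### The spectrum of $U$

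Suppose $U=\sum u_jP_j$ has simple spectrum over a differential field. Suppose also that $[U,C]=0$ and $DU=C-[\mu,C]$ for a derivation $D$. Then

$$
C=\sum_j(Du_j)P_j. \tag{4.1}
$$

Indeed, differentiating $P_k^2=P_k$ gives $P_j(DP_k)P_j=0$. Hence $\operatorname{tr}(P_jDU)=Du_j$, while $\operatorname{tr}(P_j[\mu,C])=0$.

For a matrix $W$, put $\Delta(W)=\det(e,We,\dots,W^{n-1}e)$.

**Lemma 4.1.** *In a generically semisimple homogeneous system, both $\Delta(U)$ and the discriminant $\operatorname{disc}(U)$ of the characteristic polynomial are nonzero in $R$.*

**Proof.** Diagonalize the $C_i$ simultaneously over an algebraic closure of $\operatorname{Frac}R$, to which the $D_i$ extend. Since $C_ie=e_i$, the $C_i$ span all diagonal matrices, and all coordinates of $e$ in the eigenbasis are nonzero. In particular $U$ is diagonal.

Write $U=\sum u_jP_j$, with $P_j$ the rank-one projectors of this basis. The trace computation proving (4.1) applies to these projectors and gives $C_i=\sum_j(D_iu_j)P_j$. So the matrix $(D_iu_j)$ is invertible, and the $u_j$ are distinct. Vandermonde's formula gives $\Delta(U)\ne0$. ∎

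### The equation on a line

Let $\Omega\subset\mathbb C^n$ be the nonempty open set where the lowest homogeneous part of $\Delta(U)\operatorname{disc}(U)$ is nonzero. Fix $a\in\Omega$ and substitute $x=sa$. We keep the letters $U,C_i$ for the resulting matrices over $\mathcal O$. Then $U$ still has simple spectrum and cyclic vector $e$.

Put $\kappa_i=1$ for $i\le r$ and $\kappa_i=sa_i$ for $i>r$. Set $C=\sum\kappa_iC_i$ and $\kappa=\sum\kappa_ie_i$. By the chain rule,
$$\theta U=\mathbf BC,\qquad [U,C]=0,\qquad Ce=\kappa,\qquad\text{where }\mathbf B=1-\operatorname{ad}\mu.$$

If $\Delta(W)\ne0$, there is a unique matrix commuting with $W$ and sending $e$ to a given vector $b$. It is
$$\Phi(W,b)=(b,Wb,\dots,W^{n-1}b)\,(e,We,\dots,W^{n-1}e)^{-1}.$$
Thus $C=\Phi(U,\kappa)$, and $U$ is a formal solution of the rational differential equation

$$
\theta W=\mathbf B\,\Phi(W,\kappa(s)). \tag{4.2}
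$$

**Proposition 4.2.** *The linearization of (4.2) along $U$ is regular singular.*

**Proof.** Work over an extension $K'=\mathbb C((s^{1/h}))$ containing the eigenvalues $u_j$ of $U$. Let $\mathfrak g=\operatorname{End}V\otimes K'$. The centralizer $\mathfrak h$ of $U$ in $\mathfrak g$ has basis $C_1,\dots,C_n$.

The linearization is $\theta X=\mathbf BZ(X)$, where $Z$ is the derivative of $\Phi(\cdot,\kappa)$ at $U$. Differentiating $[W,\Phi]=0$ and $\Phi e=\kappa$ gives

$$
[U,Z(X)]=[C,X],\qquad Z(X)e=0. \tag{4.3}
$$

These two conditions determine $Z(X)$, because $e$ is cyclic.

We first show that $X_i=\mathbf BC_i$ solves the linearization. Differentiating $C_ie=e_i$ gives $(\theta C_i)e=0$. Differentiating $[U,C_i]=0$ and using the Jacobi identity gives
$$[U,\theta C_i]=[[\mu,C],C_i]=[[\mu,C_i],C]=[C,X_i].$$
So $Z(X_i)=\theta C_i$, and therefore $\theta X_i=\mathbf BZ(X_i)$.

Next we apply Proposition 2.1 to the operators $\operatorname{ad}U$, $\operatorname{ad}C$ and $\mathbf B$ on $\mathfrak g$. By (4.1), the first two act on $P_j\mathfrak gP_k$ as the scalars $u_j-u_k$ and $\theta(u_j-u_k)$. Moreover,
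$$\theta(\operatorname{ad}U)=\operatorname{ad}C+[\mathbf B,\operatorname{ad}C].$$
Passing to the variable $s^{1/h}$ merely multiplies $\theta$ and $C$ by $h$. So the system $\theta X=\mathbf B\Gamma X$ is regular singular. Here $\Gamma$ vanishes on $\mathfrak h$ and acts on $P_j\mathfrak gP_k$, for $j\ne k$, as $\theta(u_j-u_k)/(u_j-u_k)$.

We have $[U,\Gamma X]=[C,X]$. By (4.3), $Z(X)-\Gamma X\in\mathfrak h$. Thus the two connections
$$\nabla=\theta-\mathbf BZ,\qquad \nabla'=\theta-\mathbf B\Gamma$$
differ by a linear map with image in $\mathbf B\mathfrak h$.

This subspace is spanned by the $\nabla$-horizontal elements $X_i$. It is therefore stable under both connections, and they agree on $\mathfrak g/\mathbf B\mathfrak h$. Hence $(\mathfrak g,\nabla)$ is an extension of a quotient of $(\mathfrak g,\nabla')$ by a trivial connection. It is regular singular. ∎

### End of the proof

By Proposition 4.2 and Lemma 3.1, $U(sa)$ converges for each $a\in\Omega$. So does $C_i(sa)=\Phi(U(sa),e_i)$, since its entries are power series that are quotients of convergent series. Lemma 3.2 proves part 1.

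For part 2, let $L(a)$ be an order of uniqueness given by Lemma 3.1, chosen larger than $v(\Delta(U(sa)))$. The sets $\Omega_L=\{a\in\Omega:L(a)\le L\}$ cover $\Omega$. By Baire's theorem, one of them is Zariski dense in $\mathbb C^n$. Fix such an $L$.

Let $U'\equiv U\bmod\mathfrak m^L$ and $a\in\Omega_L$. Then $\Delta(U'(sa))\ne0$, so $U'(sa)$ also solves (4.2). Hence $U'(sa)=U(sa)$. Every homogeneous part of $U'-U$ vanishes on $\Omega_L$, so $U'=U$. Finally, $C_i'=\Phi(U,e_i)=C_i$. ∎

## 5. Proof of Theorem B

### Part 1

We use three known results.

- **Regularity criterion** [De, II.4.1]. Suppose a flat meromorphic connection on a complex manifold is logarithmic along a dense open subset of its polar divisor. Then its restriction to any disc not contained in the divisor is regular singular.
- **Kashiwara's theorem** [K]. Suppose moreover that the local monodromies at general points of the divisor are quasi-unipotent. Then so are the local monodromies of every such restriction.
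- **Stationary phase** [M2; S, Ch. V]. The Fourier transform of a regular holonomic module on the affine line decomposes formally at infinity as $\bigoplus_ue^{-uz}\otimes\mathcal R_u$, with $\mathcal R_u$ regular singular. Up to inversion, the monodromy eigenvalues of $\mathcal R_u$ other than $1$ are local monodromy eigenvalues of the original module at $u$.

By Lemma 4.1, $U$ has simple spectrum on the complement of a proper analytic subset of $M$. Choose an analytic disc $x(s)$ with $x(0)=p$ on which the spectrum is simple for $s\ne0$.

Consider (2.2) with $\theta$ replaced by $d/ds$, with $C=\sum x_i'(s)C_i$ and with $B=-\mu$. The same computation shows that it is flat. Its poles lie on the curve $\det(\lambda-U(x(s)))=0$, which has no component in $\{s=0\}$. For $s\ne0$, formula (4.1) puts it in the form
$$dX=-\sum_j\mu P_j\,d\log(\lambda-u_j)\,X.$$

Each residue has rank at most one. It has trace zero, because $\mu$ is skew and $P_j$ is symmetric for the metric $\eta$. So the residues are nilpotent, and these local monodromies are unipotent.

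By the first two results, the restriction to $s=0$ is regular singular with quasi-unipotent monodromy at each finite pole. It is visibly Fuchsian at infinity. In terms of $y=(\lambda-U(p))^{-1}X$, it reads
$$\partial_\lambda\big((\lambda-U(p))y\big)+\mu y=0.$$

These relations define a holonomic module on the line. It is regular, because regularity in dimension one depends only on the connection away from the poles. The Fourier transform $\partial_\lambda\mapsto z$, $\lambda\mapsto-\partial_z$ turns the relations into (1.2). Stationary phase proves part 1.

### Parts 2 and 3

Let $\mathcal S$ be the space of flat sections of the deformed connection on the product of a small ball around $p$ with the universal cover of $\mathbb C^*$. They satisfy (1.2) and $\partial_iY=-zC_iY$. Restriction identifies $\mathcal S$ with the solution space of (1.2) at each point $x$ of the ball.

Call $\phi\in\mathbb R$ *admissible at $x$* if $\operatorname{Re}((u-u')e^{i\phi})\ne0$ for all distinct eigenvalues $u,u'$ of $U(x)$. For such $\phi$, Borel summation [PvS, Ch. 7–8] lifts the formal decomposition of part 1 to a canonical decomposition
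$$\mathcal S=\bigoplus_uW_u^\phi(x).$$
For nonzero $Y\in W^\phi_u(x)$, the norm of $e^{uz}Y(x,z)$ is bounded above and below by powers of $|z|$ as $z\to\infty$ with $\phi\le\arg z\le\phi+\pi$.

These decompositions determine the data at infinity. Start with a basis $Y_0$ adapted to $W^\phi(x)$. There are unique bases $Y_k$ adapted to $W^{\phi+k\pi}(x)$ for which the transition matrices $Y_k^{-1}Y_{k+1}$ are block unitriangular. These matrices are the Stokes matrices. The formal monodromy $M_f$ is defined by $Y_2(e^{2\pi i}z)=Y_0(z)M_f$.

**Lemma 5.1.** *Let $\phi$ be admissible at $p$. If $x$ is close enough to $p$ and $\phi$ is admissible at $x$, then*
$$W_u^\phi(p)=\bigoplus_{u'\text{ near }u}W_{u'}^\phi(x).$$

**Proof.** Choose $\epsilon>0$ with $|\operatorname{Re}((u-\tilde u)e^{i\phi})|\ge4\epsilon$ for all distinct eigenvalues $u,\tilde u$ of $U(p)$. For $x$ near $p$, each eigenvalue of $U(x)$ is within $\epsilon$ of an eigenvalue of $U(p)$. Also, Gronwall's inequality gives $|Y(x,z)|\le e^{\epsilon|z|}|Y(p,z)|$ for all $Y\in\mathcal S$.

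Suppose $Y\in W_u^\phi(p)$ has a nonzero component in $W^\phi_{u'}(x)$, where $u'$ is near $\tilde u\ne u$. On all but finitely many rays $\arg z=\vartheta\in[\phi,\phi+\pi]$, the components at $x$ have different exponential growth rates. Comparing growth on those rays gives
$$-\operatorname{Re}(\tilde ue^{i\vartheta})-\epsilon\le-\operatorname{Re}(ue^{i\vartheta})+\epsilon.$$
By continuity, $\operatorname{Re}((u-\tilde u)e^{i\vartheta})\le2\epsilon$ on the whole interval. This fails at one endpoint.

So the left side of the asserted equality is contained in the right side, for every $u$. Both families of subspaces sum directly to $\mathcal S$, so equality holds. ∎

The same neighbourhood of $p$ works for all the directions $\phi+k\pi$.

On a submanifold as in part 2, exactly one eigenvalue $u'$ is near each $u$, and $\phi$ stays admissible. By Lemma 5.1, the decompositions of $\mathcal S$ are constant along it. Hence so are the bases $Y_k$, the Stokes matrices and $M_f$. The Levelt solution at $z=0$ can be chosen flat on any Frobenius manifold [D1]. So the central connection matrix is constant too. This proves part 2.

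Now let $U(x)$ have simple spectrum. In Dubrovin's normalization [D1],
$$Y_1=Y_0S,\qquad Y_2=Y_1(S^T)^{-1},\qquad Y_2(e^{2\pi i}z)=Y_0(z).$$
The matrix $S$ is triangular when the eigenvalues are ordered by $\operatorname{Re}(u'e^{i\phi})$. In that order, the eigenvalues near a given $u$ are consecutive.

Put $D=\bigoplus S_u$. By Lemma 5.1, the bases $Y_0$, $Y_1D^{-1}$ and $Y_2D^TD^{-1}$ are adapted to the decompositions at $p$. Their transition matrices are block unitriangular. So the formal monodromy at $p$ is $D^TD^{-1}$, which proves part 3.

### Part 4

The product decomposition is [H, Theorem 2.11]. Put $P_\alpha=\varepsilon_\alpha\circ$ and $A_\alpha=T_pM_\alpha$. Each $A_\alpha$ is a local algebra, so $U(p)=\sum u_\alpha P_\alpha$.

Formal block diagonalization reduces (1.2) to blocks $-u+\mu_u/z+O(z^{-2})$. Here $\mu_u$ is the diagonal block of $\mu$ on the $u$-eigenspace of $U(p)$. The exponents are the eigenvalues of the $\mu_u$.

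Suppose $\alpha\ne\beta$ and $u_\alpha=u_\beta=u$. Differentiate the identity $P_\beta(U-u)P_\alpha=0$ along $\varepsilon_\alpha$ and evaluate at $p$. By (1.1),
$$0=P_\beta(P_\alpha-[\mu,P_\alpha])P_\alpha=-P_\beta\mu P_\alpha.$$
So it suffices to find the eigenvalues of $P_\alpha\mu P_\alpha$ on $A_\alpha$.

Since $\mathcal L_{\varepsilon_\beta}(\circ)=0$, the field $E'=E-\sum u_\beta\varepsilon_\beta$ satisfies $\mathcal L_{E'}(\circ)=\circ$. It vanishes at $p$. Let $Q=\nabla E'(p)$ be its linear part. Then $Q-1$ is a derivation of the algebra $T_pM$. Hence $Q$ preserves $A_\alpha$ and all powers of its maximal ideal.

We claim that $P_\alpha(\nabla\varepsilon_\beta)P_\alpha$ is a multiplication operator on $A_\alpha$. Let $\omega=\eta(e,\cdot)$, which is closed. The form $\eta(\varepsilon_\beta,\cdot)$ restricts to $\delta_{\alpha\beta}\omega$ on $M_\alpha$, so its restriction is closed. Thus $\eta(\nabla_X\varepsilon_\beta,Y)$ is symmetric in $X,Y\in A_\alpha$, and
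$$2\eta(\nabla_X\varepsilon_\beta,Y)=(\mathcal L_{\varepsilon_\beta}\eta)(X,Y)=(\mathcal L_{\varepsilon_\beta}\omega)(X\circ Y).$$
Since $\eta$ is invariant and non-degenerate on $A_\alpha$, the claim follows.

So on $A_\alpha$ the operator $P_\alpha\mu P_\alpha$ is a multiplication operator minus $Q$. A multiplication operator acts as a single scalar $c_\alpha$ on the associated graded of the maximal ideal filtration. The eigenvalues are therefore $c_\alpha-w_{\alpha,j}$. The operator $P_\alpha\mu P_\alpha$ is skew, so its trace vanishes, and $c_\alpha=\bar w_\alpha$. ∎

## 6. Proof of Corollary C

As in [CI, §2], choose a homogeneous basis $e_i$ of $H^{\rm ev}(X,\mathbb C)$ such that $e_1,\dots,e_r$ is an integral basis of $H^2$ that is nonnegative on effective curves. Let $t_i$ be the dual coordinates and $Q_i$ the Novikov variables.

By the divisor axiom, the quantum product has coefficients in $R$, where $x_i=Q_ie^{t_i}$ for $i\le r$ and $x_i=t_i$ for $i>r$. The unit axiom, WDVV and the dimension axiom give (1.1). The hypothesis says that this system is generically semisimple.

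By Theorem A(1), the third derivatives of the potential converge. Every monomial in its positive-degree part contains some $x_i$ with $i\le r$, and $D_i^3$ multiplies that monomial by a positive integer. Hence the potential converges, which proves part 1.

The series $\operatorname{disc}(U)$ is convergent and nonzero, so the analytic quantum product is generically semisimple. Theorem 1.1 of [CI] states that formal semisimplicity, genus-zero convergence and analytic semisimplicity together imply NF-convergence of the total descendant potential. This gives part 2.

Part 3 follows from Theorem A(2), since $U\bmod\mathfrak m^L$ involves finitely many invariants. Part 4 follows from part 1 and Theorem B(1). ∎
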